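\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Hodge degeneration and admissibility for all cocompact quotients of Drinfel'd's symmetric space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{satz}{Theorem}[section]
\newtheorem{kor}[satz]{Corollary}
\newtheorem{lem}[satz]{Lemma}
\newtheorem{pro}[satz]{Proposition}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\bN}{{\bf N}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\LL}{{\mathbb L}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\Bc}{{\mathbb B}_{cris}}
\newcommand{\OB}{{\mathcal O}{\mathbb B}_{dR}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}
\maketitle
\footnotetext[0]{\textit{Mathematics Subject Classification}. Primary 14F30}
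\footnotetext[0]{\textit{Key words and phrases}. Drinfel'd's symmetric space, Hodge spectral sequence, crystalline local system, monodromy weight conjecture}

\begin{abstract}
Let $X$ be Drinfel'd's symmetric space of dimension $d$ over a $p$-adic field $K$, and let $X_\Gamma$ be its quotient by a cocompact discrete torsionfree subgroup $\Gamma$ of ${\rm SL}_{d+1}(K)$. For coefficients in rational representations, Grosse-Kl\"onne proved Hodge degeneration and weak admissibility of the cohomology of $X_\Gamma$, provided that $X_\Gamma$ comes from a Shimura variety. (I) We prove both statements for every $\Gamma$ and, if $d\ge2$, for every finite dimensional representation of $\Gamma$, endowed with a canonical Hodge filtration. This proves Schneider's degeneration conjecture. (II) For $d\ge 2$ we classify the crystalline local systems on $X_\Gamma$. We deduce the $p$-adic monodromy weight conjecture for every smooth projective scheme over the semistable model of $X_\Gamma$.
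\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $K$ be a finite extension of $\Qp$ and let $X\subset{\mathbb P}^d_K$ be Drinfel'd's symmetric space. For a cocompact discrete torsionfree subgroup $\Gamma$ of $G={\rm SL}_{d+1}(K)$, the quotient $X_\Gamma=\Gamma\backslash X$ is a smooth projective variety with a strictly semistable model $\fX_\Gamma$. For special $\Gamma$ it carries a universal abelian scheme, which governs the $p$-adic Hodge theory of its local systems. We obtain the same Hodge theoretic conclusions for all $\Gamma$, and for a larger class of coefficients.

{\bf (a)} A finite dimensional $K[\Gamma]$-module $M$ defines a vector bundle with connection on $X_\Gamma$, with cohomology $H^*_{dR}(X_\Gamma,M)$. Suppose that $M$ is an irreducible $K$-rational representation. Schneider \cite{schn} replaced its de Rham complex by a quasiisomorphic complex $D^\bullet(M)$ of equivariant vector bundles, whose global sections are holomorphic discrete series representations of $G$. He conjectured that the reduced Hodge spectral sequence
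\begin{gather}E_1^{st}=H^t(\Gamma,D^s(M)(X))\Rightarrow H^{s+t}_{dR}(X_\Gamma,M)\label{red}\end{gather}
degenerates in $E_1$. He also conjectured that the resulting filtration $F^\bullet_{red}$ of $H^d_{dR}(X_\Gamma,M)$ is opposite to the filtration $F^\bullet_\Gamma$ defined by the covering $X\to X_\Gamma$.

{\bf (b)} Grosse-Kl\"onne \cite{gk} proved two theorems on these cohomology groups. The first, \cite{gk} Theorem 3.3, is the monodromy weight conjecture for $d\ge2$, for all $\Gamma$ and all $K[\Gamma]$-modules. The second, \cite{gk} Theorem 4.2, concerns a filtered $F$-isocrystal ${\mathfrak E}_M$ attached to a $K$-rational $M$. It says that the Hodge spectral sequence of ${\mathfrak E}_M$, which contains (\ref{red}) as a direct summand, degenerates, and that its $d$-th cohomology group is weakly admissible. Here $\Gamma$ is assumed to be {\it of arithmetic type}, meaning that $\fX_\Gamma$ occurs in the uniformization of a Shimura variety as in \cite{rz}. How to recognize such $\Gamma$ is left open in \cite{gk}.

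For general $\Gamma$ the degeneration of (\ref{red}) was known for $d=1$, for $M=K$ (cf.\ \cite{is}), and for the standard representation and its dual \cite{latt}. A further case is due to Kohlhaase and Schraen \cite{ks}. For $\Gamma$-modules with an invariant lattice, Scholze (\cite{scho}, section 1) deduced the degeneration of the ordinary Hodge spectral sequence from his comparison theorem. A non-trivial rational representation never has such a lattice.

{\bf (c)} Let $E$ be a large coefficient field. We say that an $E[\Gamma]$-module is {\it of product type} if it has the form $M=U\otimes\bigotimes_{\tau:K\to E}M_\tau$, where $U$ has an invariant lattice and $M_\tau$ is an irreducible algebraic representation on which $\Gamma$ acts through $\tau$. To such an $M$ we attach a filtered $F$-isocrystal $\cN(M)$. Our first result (Theorem \ref{main} and Proposition \ref{rigid}) is the following.

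\medskip
{\it Let $\Gamma$ and $d\ge1$ be arbitrary and let $M$ be of product type. The Hodge spectral sequence of $\cN(M)$ degenerates in $E_1$, and all cohomology groups of $\cN(M)$ are weakly admissible. The same holds for the ${\mathfrak E}_M$. If $d\ge2$, every finite dimensional $\Qp[\Gamma]$-module becomes a direct sum of modules of product type over a suitable $E$.}
\medskip

Thus the second theorem of \cite{gk} holds in the full generality of the first. In particular {\it Schneider's degeneration conjecture is true}. For every non-trivial irreducible $K$-rational $M$ we obtain (Theorem \ref{hodge})
$$H^t(\Gamma,D^s(M)(X))=0\quad(t\ne d-s),\qquad \dim H^{d-s}(\Gamma,D^s(M)(X))=\dim H^d(\Gamma,M).$$
In \cite{gk} Corollary 2.2 the first formula is conditional on the degeneration conjecture, and the second on both conjectures of (a).

The proof follows Scholze's idea of applying a comparison theorem with coefficients directly on $X_\Gamma$. The lattice which $M$ lacks is supplied by the Tate module of Drinfel'd's universal $p$-divisible group, whose Dieudonn\'e module is described in \cite{rz} and \cite{gk}. For $d=1$ and $K=\Qp$ the resulting local systems on $X$ and its coverings have been studied by Vanhaecke \cite{van}. The passage to arbitrary $\Gamma$-modules rests on Margulis' superrigidity theorem.

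{\bf (d)} For $d\ge2$ there are essentially no other coefficients with good reduction. Let $\V_M$ be the \'etale local system belonging to $\cN(M)$. We show (Theorem \ref{class}) that {\it every crystalline local system on $X_\Gamma$ is, after extending coefficients, a direct sum of local systems $\V_M\otimes W$, with $W$ a crystalline Galois representation.} Together with the first theorem of \cite{gk} this yields (Theorem \ref{mw}): {\it the $p$-adic monodromy weight conjecture holds for every scheme which is smooth and projective over $\fX_\Gamma$.} In \cite{gk} Theorem 5.7 this is shown for the powers of the universal abelian scheme, with $\Gamma$ of arithmetic type.

{\bf (e)} We neither prove nor disprove that $F^\bullet_{red}$ and $F^\bullet_\Gamma$ are opposite for all rational $M$. Corollary \ref{split} records what our results give in this direction, and the remark after it shows that they cannot formally imply the whole statement.

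Section \ref{secprod} treats $\Gamma$-modules and section \ref{seccomp} the comparison theorems. The main theorem is proved in section \ref{secuniv} and applied to (\ref{red}) in section \ref{sechol}. Sections \ref{secclass} and \ref{secmono} contain the results of (d).\\

{\it Notations:} Let $n=[K:\Qp]$ and let $k$ be the residue field of $K$, with $q=p^f$ elements. Let $K^t$ be the maximal subfield of $K$ unramified over $\Qp$. Let $\breve K$ and $F_0$ be the completed maximal unramified extensions of $K$ and $\Qp$, and let $\sigma$ be the Frobenius of $K^t$ and of $F_0$. By $E$ we denote a finite extension of $\Qp$ containing all conjugates of $K$ and a fixed element $c$ with
$$c^{n(d+1)}=p^{-1}.$$
We enlarge $E$ when necessary. The letter $\tau$ runs through the $n$ embeddings $K\to E$.

We view ${\mathbb P}^d_K$ as the space of hyperplanes in the standard representation $\cS=K^{d+1}$, with tautological subbundle ${\mathcal H}\subset\cS\otimes\cO$. Let $\fX$ be the usual formal model of $X$. Since $\Gamma$ acts freely on the Bruhat-Tits building and preserves the types of vertices, $\fX\to\fX_\Gamma=\Gamma\backslash\fX$ is a local isomorphism and $\fX_\Gamma$ is strictly semistable. It is projective \cite{mus}. We write $Y$ for its special fibre. As in \cite{gk}, a superscript $\Gamma$ denotes the descent of an equivariant sheaf. All $\Gamma$-modules are finite dimensional.

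\section{$\Gamma$-modules of product type}
\label{secprod}

A $\Gamma$-module over $\Qp$ or $E$ is called {\it bounded} if it contains a $\Gamma$-stable lattice.\\

{\bf Definition} An $E[\Gamma]$-module is {\it of product type} if it has the form
\begin{gather}M=U\otimes_E\bigotimes_\tau M_\tau.\label{prod}\end{gather}
Here $U$ is bounded, and $M_\tau$ is the irreducible algebraic representation of ${\rm GL}_{d+1}/E$ of some highest weight $\lambda_\tau=(\lambda_{\tau,0}\ge\ldots\ge\lambda_{\tau,d}=0)$, on which $\Gamma$ acts through $\tau$. We put $r_\tau=\sum_j\lambda_{\tau,j}$ and $r=\sum_\tau r_\tau$.\\

Let ${\bf G}$ be the Weil restriction of ${\rm SL}_{d+1}$ from $K$ to $\Qp$, so that $G={\bf G}(\Qp)$.

\begin{lem}\label{inv} Let $\Gamma'\subset\Gamma$ be of finite index. Let $\alpha$ be an algebraic representation of ${\bf G}$ on a $\Qp$-vector space, and let $\beta$ be a bounded representation of $\Gamma'$ on the same space. A vector $m$ which is fixed by $\alpha(\gamma)\beta(\gamma)$ for all $\gamma\in\Gamma'$ is fixed by $\alpha(G)$.
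\end{lem}

{\sc Proof:} The set $\alpha(\Gamma')m=\beta(\Gamma')m$ is bounded. As $G/\Gamma'$ is compact, $\alpha(G)m$ is bounded too. For nilpotent $x\in{\mathfrak{sl}}_{d+1}(K)$ the function $t\mapsto\alpha(\exp tx)m$ on $\Qp$ is therefore a bounded polynomial, hence constant. The elements $\exp x$ generate $G$.\hfill$\Box$\\

Applied to spaces of homomorphisms, the lemma shows that the $\Gamma$-module (\ref{prod}) determines the action of $G$ on its algebraic factor, and hence the $\lambda_\tau$. It also shows that $M$ and its dual $M^*$ have no non-zero invariants if some $\lambda_\tau$ is non-zero.

The following is a variant of a familiar consequence of superrigidity.

\begin{pro}\label{rigid} Let $d\ge2$ and let $M$ be a $\Qp[\Gamma]$-module. For $E$ large enough, $M\otimes_{\Qp}E$ is a direct sum of absolutely irreducible modules of product type.
\end{pro}

{\sc Proof:} We use three facts, valid for $\Gamma$ and its subgroups of finite index.

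(1) Every finite dimensional complex representation is unitary (\cite{mar} IX (5.12), cf.\ the proof of \cite{gk} Lemma 3.1). Hence all modules over $\Qp$ or $E$ are semisimple.

(2) The abelianization is finite, by Kazhdan's property (T) (\cite{mar}, Chapter III).

(3) Let $H$ be a connected adjoint $\Qp$-simple group. A homomorphism to $H(\Qp)$ with unbounded and Zariski dense image extends to a continuous homomorphism on $G$ (\cite{mar} VII (5.6)).

Let $\rho$ denote the action on $M$. Let $H$ be the identity component of the Zariski closure of $\rho(\Gamma)$ and let $\Gamma'=\rho^{-1}(H(\Qp))$, a normal subgroup of finite index. By (1) the group $H$ is reductive, and by (2) it is semisimple. Write its adjoint group as a product of $\Qp$-simple groups $H_a$, with Lie algebras ${\mathfrak h}_a$. Let $A$ be the set of those $a$ for which $\Gamma'$ has unbounded image in $H_a(\Qp)$.

For $a\in A$, (3) gives a continuous, hence analytic, extension $\rho_a:G\to H_a(\Qp)$. Its derivative $d\rho_a$ is non-zero, because $G$ has no proper open normal subgroup. The image of $d\rho_a$ is normalized by a Zariski dense subgroup of $H_a$, so it is all of ${\mathfrak h}_a$. As ${\bf G}$ is semisimple and simply connected, $\sum_{a\in A}d\rho_a$ is the derivative of an algebraic homomorphism $\alpha:{\bf G}\to H$.

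For $a\notin A$ the projection of $\alpha$ to $H_a$ is trivial. For $a\in A$ it equals $\rho_a$ on $G$. Indeed, both $\Ad(\alpha(g))$ and $\Ad(\rho_a(g))$ send $d\rho_a(x)$ to $d\rho_a(\Ad(g)x)$, the map $d\rho_a$ is onto, and $H_a$ is adjoint.

Put $\beta(\gamma)=\alpha(\gamma)^{-1}\rho(\gamma)$ for $\gamma\in\Gamma$. If $\gamma\in\Gamma'$, then $\beta(\gamma)$ has trivial image in $H_a$ for all $a\in A$, so it commutes with $\alpha({\bf G})$. Hence $\beta|_{\Gamma'}$ is a homomorphism. Its image in $\prod_aH_a(\Qp)$ is bounded. As $H(\Qp)\to\prod_aH_a(\Qp)$ is proper, $\beta(\Gamma')$ is bounded.

Now let $\gamma\in\Gamma$ be arbitrary. Then $\rho(\gamma)$ intertwines the representation $\alpha\beta$ of $\Gamma'$ with its conjugate by $\gamma$. Lemma \ref{inv}, applied to the space of linear maps between these two representations, gives
$$\rho(\gamma)\alpha(g)\rho(\gamma)^{-1}=\alpha(\gamma g\gamma^{-1})\qquad(g\in G).$$
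So $\beta(\gamma)$ commutes with $\alpha$ as well. Thus $\beta$ is a homomorphism on $\Gamma$, and it is bounded because $\Gamma'$ has finite index.

Finally, decompose $M\otimes E$ into isotypic components for ${\bf G}_E=\prod_\tau{\rm SL}_{d+1}$. The multiplicity spaces are bounded $\Gamma$-modules via $\beta$, so each component is of product type. Enlarge $E$ and use (1) to split the multiplicity spaces into absolutely irreducible modules $U$. The corresponding modules (\ref{prod}) have only scalar endomorphisms by Lemma \ref{inv}. Being semisimple, they are absolutely irreducible.\hfill$\Box$

\section{Filtered $F$-isocrystals and local systems}
\label{seccomp}

Let $(L,L_0)$ be $(K,K^t)$ or $(\breve K,F_0)$. A {\it filtered $\Gamma$-isocrystal over $L$} is a triple $\cN=(\bN,\Phi,\Fil^\bullet)$ consisting of\\
--- an $L_0[\Gamma]$-module $\bN$,\\
--- a $\sigma$-linear bijection $\Phi$ of $\bN$ commuting with $\Gamma$,\\
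--- a finite $\Gamma$-stable filtration of $\bN\otimes_{L_0}\cO_{X_L}$ by subbundles which satisfies Griffiths transversality for the connection ${\rm id}\otimes d$.

It descends to a filtered convergent $F$-isocrystal on $\fX_\Gamma\otimes\cO_L$. We write $\cN_{dR}$ for the underlying filtered bundle with connection on $X_{\Gamma,L}$. Its de Rham complex is filtered by ${\mathcal F}^s=\Fil^{s-\bullet}\cN_{dR}\otimes\Omega^\bullet$. This gives the Hodge spectral sequence
\begin{gather}E_1^{st}=H^{s+t}(X_{\Gamma,L},{\mathcal F}^s/{\mathcal F}^{s+1})\Rightarrow H^{s+t}_{dR}(X_{\Gamma,L},\cN_{dR}).\label{hss}\end{gather}
For $L=K$ let $H^i(\cN)$ be the log crystalline cohomology of $Y$ with coefficients in $\cN$, relative to $T=({\rm Spf}(W(k)),1\mapsto0)$. As in \cite{gk} we identify it with log convergent cohomology. The Hyodo-Kato isomorphism $H^i(\cN)\otimes_{K^t}K\cong H^i_{dR}(X_\Gamma,\cN_{dR})$, for a fixed uniformizer, makes it a filtered $(\varphi,N)$-module.

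By a {\it local system} on $X_{\Gamma,L}$ we always mean a sheaf $\V=\LL[1/p]$ on the pro-\'etale site, with $\LL$ a lisse ${\mathbb Z}_p$-sheaf. The existence of the global lattice $\LL$ is essential. We use the period sheaves $\Bc$ and $\OB$, see \cite{scho} and \cite{gy}.\\

{\bf Definition} A local system $\V$ {\it realizes} $\cN$ if there is a Frobenius equivariant isomorphism
\begin{gather}\V\otimes\Bc\cong\bN^\Gamma\otimes_{L_0}\Bc\label{ass}\end{gather}
whose scalar extension $\V\otimes\OB\cong\cN_{dR}\otimes_{\cO}\OB$ identifies the filtrations.\\

The latter isomorphism is automatically horizontal. So $\V$ is de Rham in the sense of \cite{scho}, with $D_{dR}(\V)=\cN_{dR}$. The right hand side of (\ref{ass}) is the value on $\Bc$ of the locally constant $F$-isocrystal defined by $\bN$. So $\V$ is also crystalline, a fortiori semistable, and associated with this $F$-isocrystal in the sense of \cite{gy}, section 4.

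We need the following two comparison theorems.

\begin{satz}\label{comp} (a) {\rm (Scholze, \cite{scho} Theorem 8.4)} Let $\V$ be a de Rham local system on a smooth proper rigid space $Z$ over $K$. The Hodge spectral sequence of $D_{dR}(\V)$ degenerates in $E_1$. The Galois representation $H^i_{et}(Z_{\overline K},\V)$ is de Rham, and its $D_{dR}$ is $H^i_{dR}(Z,D_{dR}(\V))$.

(b) {\rm (\cite{ddy} Theorem 1.1)} Let $Z$ be the generic fibre of a proper semistable formal $\cO_K$-scheme with special fibre $Z_0$. Let $\V$ be a semistable local system on $Z$, associated with the $F$-isocrystal ${\mathcal E}$. There is an isomorphism
$$H^i_{et}(Z_{\overline K},\V)\otimes_{\Qp}B_{st}\cong H^i_{crys}(Z_0/T,{\mathcal E})\otimes_{K^t}B_{st}$$
which respects the Galois actions, $\varphi$, $N$ and, over $B_{dR}$, the filtrations.
\end{satz}

Statement (b) goes back to Faltings \cite{falm}; see also Andreatta and Iovita \cite{ai}. In the stated generality it was first proved by Du, Moon and Shimizu, as explained in the introduction of \cite{ddy}. If $\V$ realizes $\cN$ over $K$, the theorem says that (\ref{hss}) degenerates, that $H^i_{et}(X_{\Gamma,\overline K},\V)$ is semistable, and that
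\begin{gather}D_{st}(H^i_{et}(X_{\Gamma,\overline K},\V))\cong H^i(\cN).\label{dst}\end{gather}
In particular $H^i(\cN)$ is then weakly admissible.

\begin{lem}\label{perm} (a) Direct sums, tensor products, Tate twists and direct summands of realizable objects are realizable.

(b) A filtered $\Gamma$-isocrystal over $K$ is realizable if and only if its base change to $\breve K$ is.
\end{lem}

{\sc Proof:} For any $\cN$ let $\V(\cN)$ be the sheaf of Frobenius invariant sections of $\bN^\Gamma\otimes\Bc$ whose image in $\cN_{dR}\otimes\OB$ lies in $\Fil^0$. By the fundamental exact sequence (cf.\ \cite{bri}, section 6.2), the Frobenius invariant sections of $\Bc$ which lie in $\Fil^0$ form the sheaf $\widehat{\mathbb Q}_p$. Hence, if $\V$ realizes $\cN$, then (\ref{ass}) identifies $\V$ with $\V(\cN)$. In particular the realization is functorial in $\cN$.

(a) Only direct summands need an argument. An idempotent endomorphism $e$ of $\cN$ acts on $\V(\cN)=\LL[1/p]$, compatibly with (\ref{ass}). So $(e\LL)[1/p]$ realizes $e\cN$.

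(b) Necessity is clear. Suppose that $\breve\LL[1/p]$ realizes the base change of $\cN$. The tower of the $X_{\Gamma,K'}$, for $K'/K$ finite unramified, is a pro-\'etale covering of $X_\Gamma$. Restricting to it amounts to passing to $X_{\Gamma,\breve K}$ (\cite{scho}, section 3). Thus $\V(\cN)$ restricts to $\breve\LL[1/p]$. It follows that $\V(\cN)$ is locally free over $\widehat{\mathbb Q}_p$. The natural map $\V(\cN)\otimes\Bc\to\bN^\Gamma\otimes\Bc$ has the properties required of (\ref{ass}), since these are local. It remains to find a global lattice.

Lattices exist locally (\cite{kl}, sections 8.4 and 9.1). Choose a finite affinoid covering $\{U_a\}$ of $X_\Gamma$ and lattices $\LL_a$ in $\V(\cN)|_{U_a}$. By quasicompactness there is an $m$ with $p^m\LL_a\subset\breve\LL\subset p^{-m}\LL_a$ over $U_{a,\breve K}$ for all $a$. So $\breve\LL$ is described there by an open and closed subspace of the base change to $\breve K$ of the finite \'etale $U_a$-space $p^{-m}\LL_a/p^m\LL_a$. There are only finitely many such subspaces. Therefore $\breve\LL$ has finitely many conjugates under the unramified Galois group of $K$. Their sum is a lattice which descends to $X_\Gamma$.\hfill$\Box$

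\section{The $F$-isocrystals $\cN(M)$ and the universal $p$-divisible group}
\label{secuniv}

Let $R$ be an algebraic representation of ${\rm GL}_{d+1}$. Let $\Fil^sR$ be the sum, over $s'\ge s$, of the subspaces on which ${\rm diag}(a,1,\ldots,1)$ acts by $a^{-s'}$. This filtration is preserved by the stabilizer of the hyperplane spanned by the last $d$ basis vectors of $\cS$. It therefore spreads out to a homogeneous filtration of $R\otimes\cO$ on ${\mathbb P}^d$, which we restrict to $X$ and call the {\it standard filtration}.

The Lie algebra maps $\Fil^sR$ into $\Fil^{s-1}R$, so Griffiths transversality holds. The standard filtration is functorial in $R$ and compatible with tensor products. For $R=\cS$ we have $\Fil^{-1}=\cS\otimes\cO$, $\Fil^0={\mathcal H}$ and $\Fil^1=0$. For $R$ irreducible of degree $r$, our $\Fil^s$ is the $f^{s+r}$ of \cite{gk}, section 1.

For $M$ as in (\ref{prod}) we define a filtered $\Gamma$-isocrystal over $K$, with an action of $E$, by
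$$\cN(M)=(M\otimes_{\Qp}K^t,\ c^r\otimes\sigma,\ \Fil^\bullet).$$
To define the filtration write
\begin{gather}M\otimes_{\Qp}\cO_X=\bigoplus_\tau M\otimes_{K,\tau}\cO_X.\label{taudec}\end{gather}
On the summand indexed by $\tau$ we use the standard filtration of the factor $M_\tau$, and place all other factors in degree $0$. The definition makes sense, more generally, if each $M_\tau$ is any homogeneous polynomial representation of degree $r_\tau$. We extend it to direct sums. By Proposition \ref{rigid}, $\cN(M)$ is then defined for every $\Gamma$-module if $d\ge2$ and $E$ is large enough. By Lemma \ref{inv} its filtration depends only on the $\Gamma$-module $M$.

We compare this with the objects of \cite{gk}. Let $R$ be a homogeneous polynomial representation of degree $r$ over $K$. Let $P\ne0$ be a finite free $K\otimes_{\Qp}F_0$-module with a bijective $1\otimes\sigma$-linear operator $\Phi$, isoclinic of slope $-r/(n(d+1))$. Let $\cN(R,P)$ be the following filtered $\Gamma$-isocrystal over $\breve K$. Its underlying module is $R\otimes_KP$, with $\Gamma$ acting on $R$ and $\Phi$ acting on $P$. The field $K$ acts in two ways on $(R\otimes_KP)\otimes_{F_0}\cO_{X_{\breve K}}$, through $R$ and through the structure sheaf. The direct summand on which the two actions agree gets the standard filtration of $R$. Its natural complement is placed in degree $0$.

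\begin{lem}\label{dm} For each $\tau$, the object $\cN(R,P)\otimes_{K,\tau}E$ is a direct sum of copies of the base change to $\breve K$ of $\cN(R\otimes_{K,\tau}E)$. In particular, $\cN(R,P)$ is realizable if and only if $\cN(R\otimes_{K,\tau}E)$ is.
\end{lem}

{\sc Proof:} The operator $c^{-r}\Phi$ on $P\otimes_{K,\tau}E$ is isoclinic of slope $0$. Let $P^0$ be the $E$-vector space of its fixed vectors. By the theorem of Dieudonn\'e and Manin we have $P\otimes_{K,\tau}E=P^0\otimes_{\Qp}F_0$, with $\Phi=c^r\otimes\sigma$. Under the resulting identification
$$(R\otimes_KP)\otimes_{K,\tau}E=\big((R\otimes_{K,\tau}E)\otimes_EP^0\big)\otimes_{\Qp}F_0,$$
the summand on which the two actions of $K$ agree becomes the summand indexed by $\tau$ in (\ref{taudec}). This proves the first claim. On the other hand, $\cN(R,P)\otimes_{K,\tau}E$ is a direct sum of $[E:\tau K]$ copies of $\cN(R,P)$. The second claim now follows from Lemma \ref{perm}.\hfill$\Box$

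\begin{pro}\label{drin} For each $\tau$, the object $\cN(\cS\otimes_{K,\tau}E)$ is realizable.
\end{pro}

{\sc Proof:} Drinfel'd's universal special formal module is a $G$-equivariant $p$-divisible group over $\fX\widehat\otimes\cO_{\breve K}$. For any $\Gamma$ it descends to a $p$-divisible group ${\mathcal G}$ over $\fX_\Gamma\widehat\otimes\cO_{\breve K}$. Let ${\mathbb D}({\mathcal G})$ be its covariant Dieudonn\'e isocrystal. We normalize it so that ${\mathbb D}(\Qp/{\mathbb Z}_p)$ is the unit object. Thus $\Fil^{-1}$ is everything, $\Fil^0$ is the kernel of the map to the Lie algebra, and $\Fil^1=0$.

By \cite{rz} 3.58--3.75, 5.48 and 5.49, made explicit in \cite{gk} Proposition 5.1 and Lemma 5.2, ${\mathbb D}({\mathcal G})$ is the descent of $\cN(\cS,P)$ for some $P$ of rank $d+1$ and slope $-1/(n(d+1))$. (In \cite{gk} the slope and the filtration degrees are larger by one.)

The rational Tate module of ${\mathcal G}$ realizes this object. This is the comparison theorem for $p$-divisible groups (\cite{fint} Theorem 7, cf.\ also \cite{sw}). We recall the argument. Let ${\rm Spa}(A,A^+)$ be an affinoid perfectoid object of the pro-\'etale site over which $T_p{\mathcal G}$ and ${\mathbb Z}_p(1)$ are constant. An element of $T_p{\mathcal G}$ is a homomorphism $\Qp/{\mathbb Z}_p\to{\mathcal G}_{A^+}$. Evaluating Dieudonn\'e crystals on $A_{cris}(A^+)$ gives a functorial and Frobenius equivariant map
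$$a_{\mathcal G}:T_p{\mathcal G}\otimes B^+_{cris}(A^+)\longrightarrow{\mathbb D}({\mathcal G})(B^+_{cris}(A^+)).$$
Modulo the kernel of Fontaine's map $\theta$ it lands in $\Fil^0{\mathbb D}({\mathcal G})\otimes A$, because $\Qp/{\mathbb Z}_p$ has zero Lie algebra. So $a_{\mathcal G}\otimes\OB$ respects the filtrations. The same holds for the Cartier dual ${\mathcal G}^\vee$. For $\mu_{p^\infty}$ the map is multiplication by Fontaine's element $t$. Hence the transpose of $a_{{\mathcal G}^\vee}$, divided by $t$, is an inverse of $a_{\mathcal G}$ over $\Bc$, and this inverse respects the filtrations as well.

Thus $\cN(\cS,P)$ is realizable, and Lemma \ref{dm} concludes the proof.\hfill$\Box$

\begin{satz}\label{main} Let $d\ge1$ and let $\Gamma\subset{\rm SL}_{d+1}(K)$ be any cocompact discrete torsionfree subgroup.

(a) For every $M$ of product type, $\cN(M)$ is realized by a local system $\V_M$ of $E$-vector spaces on $X_\Gamma$. The spectral sequence (\ref{hss}) for $\cN(M)$ degenerates in $E_1$. For every $i$ the filtered $(\varphi,N)$-module $H^i(\cN(M))$ is weakly admissible; it is $D_{st}$ of the semistable representation $H^i_{et}(X_{\Gamma,\overline K},\V_M)$.

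(b) For every irreducible $K$-rational representation $M$, the filtered $F$-isocrystal ${\mathfrak E}_M$ of \cite{gk}, section 4, is realizable. Hence \cite{gk} Theorem 4.2 holds without the hypothesis that $\Gamma$ be of arithmetic type.
\end{satz}

{\sc Proof:} (a) Let $U^0\subset U$ be a $\Gamma$-stable lattice. The finite $\Gamma$-modules $U^0/p^mU^0$ define a lisse ${\mathbb Z}_p$-sheaf on $X_\Gamma$ which is constant on $X$. It realizes $\cN(U)$, the isomorphism (\ref{ass}) being the identity on $X$.

For two modules $M'$ and $M''$ for which $\cN$ is defined, $\cN(M'\otimes_EM'')$ is a direct summand of $\cN(M')\otimes\cN(M'')$. It is cut out by the idempotent of $E\otimes_{\Qp}E$ belonging to the multiplication map. Indeed, degrees add, and the standard filtration is compatible with tensor products. By Proposition \ref{drin} and Lemma \ref{perm}(a) it follows that
$$\cN\Big(U\otimes_E\bigotimes_\tau(\cS\otimes_{K,\tau}E)^{\otimes r_\tau}\Big)$$
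is realizable. Each $M_\tau$ is a direct summand of $(\cS\otimes_{K,\tau}E)^{\otimes r_\tau}$ as a representation of ${\rm GL}_{d+1}$. The corresponding projectors respect $\Gamma$, Frobenius and the filtration. So $\cN(M)$ is realizable, and $E$ acts on its realization by functoriality. The remaining assertions follow from Theorem \ref{comp} and (\ref{dst}).

(b) Let $r$ be the degree of $M$. The isocrystal underlying ${\mathfrak E}_M$ is $(M\otimes_{\Qp}K^t)^{d+1}$. Its Frobenius is $K$-linear, commutes with ${\rm GL}_{d+1}(K)$ and is isoclinic of slope $r-r/(n(d+1))$. Its filtration is $f^\bullet$ on the summand on which the two actions of $K$ agree, and is concentrated in degree $r$ on the complement. So the $r$-th Tate twist of ${\mathfrak E}_M$ has the form $\cN(M,P)$ over $\breve K$. Now apply (a), Lemma \ref{dm} and Lemma \ref{perm}.\hfill$\Box$\\

{\it Remark:} For $d=1$ some restriction on $M$ is necessary. There are non-constant invertible functions on $X$ which transform under $\Gamma$ by a non-trivial character \cite{md}. The corresponding line bundle with connection on $X_\Gamma$ has a non-zero section but no non-zero horizontal section. So its Hodge spectral sequence does not degenerate in $E_1$, whichever filtration is used.

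\section{Holomorphic discrete series representations}
\label{sechol}

Let $R$ be irreducible of highest weight $(\lambda_0\ge\ldots\ge\lambda_d=0)$, and filter $R\otimes\Omega^\bullet_X$ by means of the standard filtration. By Schneider's computation (\cite{schn} section 3, Lemma 9; \cite{gk} Proposition 1.1), the complex ${\mathcal F}^s/{\mathcal F}^{s+1}$ is acyclic unless $s=j-\lambda_j$ for some $0\le j\le d$. For $s=j-\lambda_j$ its only cohomology sheaf lies in degree $j$; this is the vector bundle $D^j(R)$. It is the restriction of the $j$-th term of the dual BGG complex of $R$ on ${\mathbb P}^d$. By Bott's theorem \cite{bott} that term has cohomology $R$ in degree $j$ and none in other degrees, so
\begin{gather}\chi({\mathbb P}^d,D^j(R))=(-1)^j\dim R.\label{bott}\end{gather}

For $M$ as in (\ref{prod}) and a fixed $\tau$ write $M=M'\otimes_EM_\tau$ and put $D^j_\tau(M)=M'\otimes_ED^j(M_\tau)$. This is an equivariant bundle on $X\otimes_{K,\tau}E$. As $X$ is a Stein space, the summand of (\ref{hss}) indexed by $\tau$ becomes, after renumbering,
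\begin{gather}E_1^{jt}=H^t(\Gamma,D^j_\tau(M)(X))\Rightarrow H^{j+t}(X_\Gamma,(M\otimes_{K,\tau}\Omega_X^\bullet)^\Gamma).\label{redtau}\end{gather}
If $M'=E$ this is (\ref{red}), with scalars extended to $E$. If $M_\tau=E$ it is the ordinary Hodge spectral sequence. Put $\mu=\dim_EH^d(\Gamma,M)$.

\begin{satz}\label{hodge} Let $M$ be of product type. For every $\tau$ the spectral sequence (\ref{redtau}) degenerates in $E_1$. In particular Schneider's degeneration conjecture holds. If $M$ and $M^*$ have no non-zero $\Gamma$-invariants, then for $0\le j\le d$
$$\dim_EH^t(\Gamma,D^j_\tau(M)(X))=\begin{cases}\mu&\mbox{if }t=d-j,\\0&\mbox{otherwise.}\end{cases}$$
Thus the Hodge filtration of $H^d(\cN(M))$ at $\tau$ jumps in the degrees $j-\lambda_{\tau,j}$, each time with multiplicity $\mu$.
\end{satz}

{\sc Proof:} The degeneration is a direct summand of that in Theorem \ref{main}(a). Under the hypothesis on invariants, the abutment of (\ref{redtau}) vanishes in degrees other than $d$ and has dimension $(d+1)\mu$ in degree $d$. For $d\ge2$ this is a theorem of Schneider \cite{schn}, recalled in \cite{gk} section 1. For $d=1$ it follows from duality and Euler characteristics, as $\Gamma$ is free of rank equal to the genus of $X_\Gamma$. So $E_1^{jt}=0$ for $j+t\ne d$, and it suffices to show that
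$$\dim_EE_1^{j,d-j}=(-1)^{d-j}\chi(X_\Gamma\otimes_{K,\tau}E,D^j_\tau(M)^\Gamma)$$
is independent of $j$.

We use Hirzebruch's proportionality argument (cf.\ \cite{kur} for its $p$-adic form). Let ${\mathcal L}=(\cS\otimes\cO)/{\mathcal H}$ and let $h$ be its first Chern class in de Rham cohomology, on ${\mathbb P}^d$ or on $X_\Gamma$. A bundle with integrable connection has trivial Chern classes. Hence on both varieties ${\mathcal H}$ has total Chern class $(1+h)^{-1}$.

The class of an ${\rm SL}_{d+1}$-homogeneous bundle on ${\mathbb P}^d$ in the equivariant Grothendieck ring is a polynomial in ${\mathcal L}^{\pm1}$ and the exterior powers of ${\mathcal H}$. This applies to $D^j(M_\tau)$ and to the tangent bundle. Therefore the top degree part of ${\rm ch}(D^j(M_\tau))\cdot{\rm td}$ is $a_jh^d$, with the same rational number $a_j$ on both varieties. By (\ref{bott}) we have $a_j=(-1)^j\dim M_\tau$. The flat bundle defined by $M'$ has Chern character $\dim M'$. The Riemann-Roch theorem now gives
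$$\dim_EE_1^{j,d-j}=(-1)^d\,\deg_{X_\Gamma}(h^d)\,\dim_EM,$$
which does not depend on $j$.\hfill$\Box$\\

{\it Remark:} A cocompact discrete subgroup of $G$ with torsion has a torsionfree normal subgroup of finite index. Taking invariants under the finite quotient is exact. So (\ref{red}), formed with group cohomology, degenerates for such groups too.\\

We turn to the relative position of the filtrations $F^\bullet_{red}$ and $F^\bullet_\Gamma$ of $H^d_{dR}(X_\Gamma,M)$. Both are numbered from $0$ to $d+1$.

\begin{kor}\label{split} Let $M\ne K$ be an irreducible $K$-rational representation of highest weight $(\lambda_0\ge\ldots\ge\lambda_d=0)$. Let $\overline\lambda=(\lambda_0+\ldots+\lambda_d)/(d+1)$ and $\mu=\dim_KH^d(\Gamma,M)$.

(a) For $0\le i\le d-1$ the spaces $F^{i+1}_{red}$ and $F_\Gamma^{d-i}$ have complementary dimensions, and
$$(\lambda_i-\lambda_{i+1}+1)\dim_K(F^{i+1}_{red}\cap F_\Gamma^{d-i})\le\mu\sum_{j\le i}(\lambda_j-\overline\lambda).$$

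(b) We have $F^j_{red}\cap F^d_\Gamma=0$ whenever $j>\lambda_j-\overline\lambda$, in particular for $j=d$.
\end{kor}

{\sc Proof:} Fix $\tau$ and let $D=H^d(\cN(M\otimes_{K,\tau}E))$. Its Hodge filtration at $\tau$ takes the value $F^j_{red}\otimes E$ in degree $j-\lambda_j$. At the other embeddings it jumps in the degrees $0,\ldots,d$. All multiplicities are $\mu$.

By \cite{gk} section 4, the filtration $F_\Gamma^\bullet$ comes from a filtration $S^\bullet$ of $D$ by free $E\otimes K^t$-submodules stable under $\varphi$ and $N$. The quotient $S^s/S^{s+1}$ has rank $\mu$, and $\varphi^f$ acts on it by $q^{d-s}c^{rf}$. This gives the claim on dimensions. For an $E$-stable subobject of $D$, weak admissibility says that the sum of the Hodge jumps (over all embeddings, counted with $E$-dimension) is at most $n$ times the sum of the slopes (counted with rank).

(a) Let $\delta$ be the dimension of the intersection. For $S^{d-i}$ the sum of the jumps is at least $\mu\sum_{j\le i}(nj-\lambda_j)+\delta(\lambda_i-\lambda_{i+1}+1)$. The sum of the slopes, multiplied by $n$, is $\mu\sum_{j\le i}(nj-\overline\lambda)$.

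(b) By Galois descent $S^d=H\otimes_{\Qp}K^t$ with $H=(S^d)^{\varphi=c^r}$, and $N$ vanishes on $S^d$. The space $H$ is identified with $F^d_\Gamma\otimes_{K,\tau}E$. Suppose that a line in $H$ lies in $F^j_{red}\otimes E$. It generates a subobject of rank one, for which the inequality gives $j-\lambda_j\le-\overline\lambda$.\hfill$\Box$\\

{\it Remark:} Weak admissibility, the Hodge numbers and the monodromy weight theorem together do not force the two filtrations to be opposite. Take $K=\Qp$, $d=2$ and $\lambda=(3,3,0)$. Consider the module with basis $e_0,e_1,e_2$, with $\varphi e_j=p^{j-2}e_j$ and $Ne_j=e_{j-1}$ (where $e_{-1}=0$). Let the filtration jump in the degrees $-3,-2,2$, with $\Fil^{-2}=\langle e_0,e_2\rangle$ and $\Fil^2=\langle e_2\rangle$. The proper non-zero subobjects are $\langle e_0\rangle$ and $\langle e_0,e_1\rangle$, with $(t_H,t_N)=(-2,-2)$ and $(-5,-3)$. For the whole module $t_H=t_N=-3$. So it is weakly admissible, although $\ker N\subset\Fil^{-2}$.

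\section{Crystalline local systems on $X_\Gamma$}
\label{secclass}

We first show that every convergent $F$-isocrystal on $Y$ (without log poles) is of the kind considered in section \ref{seccomp}.

\begin{pro}\label{const} Every convergent $F$-isocrystal ${\mathcal E}$ on $Y$ is the descent of a constant $F$-isocrystal $(\bN,\Phi)$ on $\fX\otimes k$, with $\Gamma$ acting linearly on $\bN$ and commuting with $\Phi$.
\end{pro}

{\sc Proof:} Pull ${\mathcal E}$ back to $\fX\otimes k$. The irreducible components $Y_v$ of $\fX\otimes k$ are indexed by the vertices $v$ of the building. Each $Y_v$ is an iterated blowing up of ${\mathbb P}^d_k$. So it has a dense open subscheme $Y'_v$ which is also open in ${\mathbb P}^d_k$, with complement of codimension at least $2$ in ${\mathbb P}^d_k$.

Restriction of convergent $F$-isocrystals from a smooth $k$-variety to a dense open subscheme is fully faithful, and it is an equivalence if the complement has codimension at least $2$. These results are due to de Jong, Kedlaya and Shiho; see \cite{ked}, section 5. Hence ${\mathcal E}|_{Y'_v}$ extends to ${\mathbb P}^d_k$. A convergent isocrystal on ${\mathbb P}^d_k$ is given by a bundle with integrable connection on the rigid projective space. By GAGA this connection is algebraic, hence trivial. So ${\mathcal E}|_{Y'_v}$ is constant, and by full faithfulness ${\mathcal E}|_{Y_v}$ is constant.

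For a simplex $\eta$ the scheme $Y_\eta=\bigcap_{v\in\eta}Y_v$ is smooth and geometrically connected. The restriction maps between the spaces $H^0(Y_\eta,{\mathcal E})$ are therefore bijective, and these spaces form a locally constant coefficient system on the building. As the building is contractible, this system is constant. Its value $\bN$ carries commuting actions of $\Phi$ and $\Gamma$. We obtain isomorphisms $\bN\otimes\cO\cong{\mathcal E}|_{Y_v}$ which agree on intersections.

For any enlargement of $\fX\otimes k$, the tubes of the preimages of the $Y_v$ form an admissible covering of its generic fibre (\cite{ber} 1.1.14). The value of ${\mathcal E}$ on the tube over $Y_\eta$ depends only on ${\mathcal E}|_{Y_\eta}$. Hence our isomorphisms glue to a $\Gamma$-equivariant isomorphism $\bN\otimes\cO\cong{\mathcal E}$.\hfill$\Box$\\

We call a local system on $X_\Gamma$ {\it crystalline} if it is associated with a filtered convergent $F$-isocrystal on $\fX_\Gamma$. By the proposition, this means that it realizes a filtered $\Gamma$-isocrystal.

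Let $K'$ be the unramified extension of $K$ of degree $d+1$ and fix a point $x\in X(K')$. If $\V$ realizes $\cN$, then pulling back (\ref{ass}) to $x$ shows that the fibre $\V_x$ is a crystalline representation of ${\rm Gal}(\overline K/K')$, with
\begin{gather}D_{cris}(\V_x)=(\bN\otimes_{K^t}(K')^t,\ \Phi\otimes\sigma).\label{fibre}\end{gather}

\begin{satz}\label{class} Let $d\ge2$. Let $\V$ be a de Rham local system on $X_\Gamma$ such that the connection $D_{dR}(\V)$ becomes trivial on $X$. For $E$ large enough there is an isomorphism
$$\V\otimes_{\Qp}E\cong\bigoplus_M\V_M\otimes_EW_M.$$
Here $M$ runs through finitely many pairwise non-isomorphic absolutely irreducible $E[\Gamma]$-modules, and the $W_M$ are de Rham representations of ${\rm Gal}(\overline K/K)$ over $E$. If $\V_x$ is crystalline, then the $W_M$ and $\V\otimes E$ are crystalline. Both hypotheses hold for every crystalline local system $\V$.
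\end{satz}

{\sc Proof:} Let $Q$ be the $K[\Gamma]$-module of horizontal sections of $D_{dR}(\V)$ on $X$, so that $D_{dR}(\V)=(Q\otimes_K\cO_X)^\Gamma$. Put $Q_E=E\otimes_{\Qp}Q$. By Proposition \ref{rigid} we may assume that the evaluation map
\begin{gather}\bigoplus_MM\otimes_EQ_M\longrightarrow Q_E,\qquad Q_M=\Hom_{E[\Gamma]}(M,Q_E),\label{ev}\end{gather}
is bijective, where the $M$ are pairwise non-isomorphic, absolutely irreducible and of product type. The $Q_M$ are $E\otimes_{\Qp}K$-modules, and (\ref{ev}) is linear over this ring.

The local system ${\mathcal Hom}_E(\V_M,\V\otimes E)$ is de Rham. Its connection is $(\Hom_E(M,Q_E)\otimes_K\cO_X)^\Gamma$, whose space of horizontal sections on $X_\Gamma$ is $Q_M$. Put
$$W_M=H^0_{et}(X_{\Gamma,\overline K},{\mathcal Hom}_E(\V_M,\V\otimes E)).$$
By Theorem \ref{comp}(a) in degree $0$, the representation $W_M$ is de Rham, with $D_{dR}(W_M)=Q_M$. We have an evaluation map of local systems on $X_\Gamma$,
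$$\bigoplus_M\V_M\otimes_EW_M\longrightarrow\V\otimes E.$$
The comparison isomorphism in degree $0$ is induced by the comparison isomorphism of sheaves. Hence this map, tensored with $\OB$, is the map (\ref{ev}) tensored over $K$ with $\OB$. So its kernel and cokernel are local systems which vanish after tensoring with $\OB$. They are therefore zero.

The representation $W_M|_{{\rm Gal}(\overline K/K')}$ is contained in $\Hom_E(\V_{M,x},\V_x\otimes E)$. If $\V_x$ is crystalline, it is therefore crystalline. Since $K'/K$ is unramified, $W_M$ is crystalline. Its pull back to $X_\Gamma$ realizes $D_{cris}(W_M)$, with trivial $\Gamma$-action and constant filtration. By Lemma \ref{perm}(a), $\V\otimes E$ realizes $\bigoplus_M\cN(M)\otimes_{E\otimes K^t}D_{cris}(W_M)$. The last assertion follows from Proposition \ref{const} and (\ref{fibre}).\hfill$\Box$\\

{\it Remark:} In particular, for $d\ge2$ and $M$ absolutely irreducible, the filtration of $\cN(M)$ is forced. Any $E$-linear realizable structure on $M\otimes_{\Qp}K^t$ is a twist of $\cN(M)$ by an object of rank one with trivial $\Gamma$-action. So its filtration differs from ours only by a shift on each summand of (\ref{taudec}).

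\section{The monodromy operator}
\label{secmono}

Let $D$ be a $(\varphi,N)$-module over $K^t$ such that all eigenvalues of $\varphi^f$ are $q$-Weil numbers of integral weight. Over an algebraic closure, let $D_m$ be the sum of the generalized eigenspaces of weight $m$. We call $D$ {\it pure of weight $w$} if $N^i:D_{w+i}\to D_{w-i}$ is bijective for all $i\ge0$. This says that the monodromy filtration is the weight filtration, shifted by $w$. As $D\mapsto D_m$ is exact, purity passes to direct summands and to extensions.

\begin{satz}\label{mw} Let $d\ge2$ and let $\Gamma$ be arbitrary.

(a) Let ${\mathcal E}$ be a convergent $F$-isocrystal on $Y$ whose Frobenius eigenvalues at one closed point are Weil numbers of weight $w$. Then $H^a_{crys}(Y/T,{\mathcal E})$ is pure of weight $a+w$ for all $a$.

(b) Let $g:{\mathcal Z}\to\fX_\Gamma$ be a smooth projective morphism of $\cO_K$-schemes, and let ${\mathcal Z}_0$ be the special fibre of ${\mathcal Z}$. Then $H^m_{crys}({\mathcal Z}_0/T)$ is pure of weight $m$ for all $m$.
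\end{satz}

{\sc Proof:} (a) By Proposition \ref{const}, ${\mathcal E}$ comes from some $(\bN,\Phi)$. The eigenvalues of the linear operator $\Phi^f$ are $q$-Weil numbers of weight $w$. Fix $\tau$ and take $E$ large. By Proposition \ref{rigid} we can write $\bN\otimes_{K^t,\tau}E=\bigoplus_MM\otimes_EN_M$, with pairwise non-isomorphic absolutely irreducible $M$. As $\Phi^f$ commutes with $\Gamma$, it acts through the multiplicity spaces $N_M$. Therefore
$$H^a_{crys}(Y/T,{\mathcal E})\otimes_{K^t,\tau}E=\bigoplus_MH^a_{crys}(Y/T,M^\Gamma)\otimes_EN_M.$$
The operator $N$ acts on the first factors. The operator $\varphi^f$ acts on both factors, the coefficient module $M$ being given the identity as its Frobenius.

It remains to see that $H^a_{crys}(Y/T,M^\Gamma)$ is pure of weight $a$. For trivial $M$ this is the theorem of de Shalit \cite{ds} and Ito \cite{ito}. For non-trivial $M$ the group vanishes if $a\ne d$. For $a=d$ we regard $M$ as a $K[\Gamma]$-module via $\tau$ and apply \cite{gk} Theorem 3.3. It gives $F^s_\Gamma={\rm im}(N^s)=\ker(N^{d+1-s})$, with Frobenius acting by $q^{d-s}$ on $F^s_\Gamma/F^{s+1}_\Gamma$. This is purity of weight $d$.

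(b) The scheme ${\mathcal Z}$ is projective and strictly semistable over $\cO_K$. By Tsuji's theorem \cite{tsu}, $H^m_{et}({\mathcal Z}_{\overline K},\Qp)$ is semistable, with $D_{st}$ equal to $H^m_{crys}({\mathcal Z}_0/T)$. The Leray spectral sequence of the smooth projective morphism $g_{\overline K}$ degenerates in $E_2$ \cite{del}. So $H^m_{et}({\mathcal Z}_{\overline K},\Qp)$ is a successive extension of the representations $H^a_{et}(X_{\Gamma,\overline K},\V^b)$ with $a+b=m$, where $\V^b=R^bg_{K*}\Qp$. As $D_{st}$ is exact on semistable representations, it suffices to treat these pieces.

By \cite{scho} Theorem 8.8, $\V^b$ is de Rham, and $D_{dR}(\V^b)$ is the relative de Rham cohomology with its Gauss-Manin connection. By \cite{ogus}, section 3, this connection is the value on $\fX_\Gamma$ of a convergent $F$-isocrystal on $Y$. By Proposition \ref{const} it becomes trivial on $X$.

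The point $x$ extends to an $\cO_{K'}$-point of $\fX_\Gamma$, over which ${\mathcal Z}$ is smooth and projective. Hence $\V^b_x$ is crystalline, and by \cite{km} its Frobenius eigenvalues are Weil numbers of weight $b$. By Theorem \ref{class}, $\V^b\otimes E$ realizes a filtered $\Gamma$-isocrystal $\cN$. By (\ref{fibre}), the $F$-isocrystal underlying $\cN$ satisfies the hypothesis of (a) with $w=b$. Now (\ref{dst}) and (a) show that $D_{st}(H^a_{et}(X_{\Gamma,\overline K},\V^b\otimes E))$ is pure of weight $a+b$. The same then holds for its direct summand $D_{st}(H^a_{et}(X_{\Gamma,\overline K},\V^b))$.\hfill$\Box$

\end{document}
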